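# Cosmetic surgeries and surgery distances for Anosov flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the Ghys graph, whose vertices are three dimensional Anosov flows and whose edges are Dehn-Fried-Goodman surgeries. Dehornoy and Shannon asked whether this graph has loops of length one, i.e. whether a surgery can be cosmetic. They also asked about its large scale geometry. We prove:

1. a nontrivial surgery never gives back the same flow on the same oriented manifold, while cosmetic surgeries that reverse the orientation do exist;
2. the number of surgeries needed to turn the algebraic Anosov flow on the Brieskorn sphere $\Sigma(2,2g+1,4g+3)$ into a suspension lies between $\frac12g^2-8g-5$ and $8g^2$, although this manifold is obtained by a single Dehn surgery on a knot in $S^3$.

The first result settles the question on cosmetic surgeries. The second shows that distances in the Ghys graph are not controlled by the Dehn surgery distance between the manifolds. Our main tool is a spin cobordism attached to a sequence of surgeries, to which we apply Rokhlin's theorem and the orbifold $10/8$-theorem.

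## 1 Introduction

A flow $X_t$ generated by a nonsingular vector field $X$ on a closed $3$-manifold $M$ is *Anosov* if there is an invariant splitting $TM=E^s\oplus\mathbb RX\oplus E^u$ such that the flow contracts $E^s$ and expands $E^u$ exponentially. In this paper $M$ is always connected and orientable. We call $X_t$ *coorientable* if $E^u$, and hence $E^s$, is orientable. A *topological equivalence* between two flows is a homeomorphism that sends oriented orbits to oriented orbits.

Goodman [Goo] and Fried [Fri] showed how to produce a new Anosov flow $X_t(\gamma,k)$ from a periodic orbit $\gamma$ and an integer $k$, by a Dehn surgery along $\gamma$. Shannon [Sha] proved that the two constructions agree for transitive flows. We call this operation *Dehn-Fried-Goodman surgery*, or simply *surgery*. For non-transitive flows we mean Goodman's version.

The basic examples start from the suspension $X^0_t$ of $\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Surgery with coefficient $r\in\mathbb Z$ on the orbit of the origin gives a flow $X^r_t$ on the manifold $M(r)$ obtained by $r$-surgery on the figure-eight knot. This manifold is hyperbolic for $|r|>4$.

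Yu [Yu] studied Anosov flows on these manifolds by running the construction backwards. The invariant manifolds of a periodic orbit give it a framing, this framing tells which surgery has been done, and undoing the surgery leads back to a suspension. We also use a framing, but it is the one that the invariant bundles put on the whole manifold. No result of [Yu] is used below.

**Definition 1.1.** The *Ghys graph* $\mathbf G$ has one vertex for each topological equivalence class of Anosov flows, and one edge for each surgery with $k\neq0$. Such a surgery is *cosmetic* if $X_t(\gamma,k)$ is topologically equivalent to $X_t$. For a coorientable flow, $n(X_t)\in\mathbb N\cup\{\infty\}$ denotes the least number of surgeries that turn $X_t$ into a suspension.

Suppose that a transitive coorientable flow has a Birkhoff section of genus one whose boundary lies on $n$ orbits. Then surgeries on these orbits turn it into a suspension [Fri, Sha], so $n(X_t)\le n$.

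Christy and Ghys asked whether the transitive coorientable flows form one component of $\mathbf G$. Work on this graph has mostly consisted in constructing paths, for instance:

- Minakawa showed that all coorientable suspensions lie in one component, and Dehornoy and Shannon [DS] gave upper bounds for their distances.
- Dehornoy [De] treated the geodesic flows on spheres with three or four cone points.
- Tsang [Ts1, Ts2] treated horizontal surgeries, totally periodic flows, and flows with a first return map of Penner type.

See also the recent work of Barthelmé, Salmoiraghi and Tsang [BST].

Much less is known about obstructions. As far as we know, the only lower bounds for distances within a component come from the underlying manifolds. For example, one surgery changes the first Betti number by at most one. In the July 2026 version of [DS], Dehornoy and Shannon ask for a description of $\mathbf G$ at large scale. They also record as open the existence of cosmetic surgeries.

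### 1.1 Main results

If $M$ is oriented, then so is every manifold obtained from it by surgery. Our first result answers the question on cosmetic surgeries.

**Theorem 1.2.**

1. *Let $X_t$ be an Anosov flow on a closed oriented $3$-manifold, let $\gamma$ be a periodic orbit, and let $k\ne0$. Then there is no orientation preserving topological equivalence between $X_t$ and $X_t(\gamma,k)$.*
2. *For every $r\neq0$, the flow $X^r_t$ admits a cosmetic surgery, for which the equivalence reverses the orientation.*

**Remark 1.3.**

1. Item 1 assumes neither transitivity nor coorientability. Item 2 is an elementary observation, included to show that the orientation hypothesis is needed.
2. For a transitive flow, the coefficients of successive surgeries on one orbit add. Hence the flows $X_t(\gamma,k)$, $k\in\mathbb Z$, are pairwise inequivalent as flows on oriented manifolds. Each vertex of $\mathbf G$ occurs at most twice among them.
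3. The theorem concerns flows. It does not decide the cosmetic surgery conjecture for the underlying manifolds.

It is natural to ask next whether $n(X_t)$, when finite, is bounded in terms of the number of Dehn surgeries needed to obtain $M$ from $S^3$. For $g\geq1$ set
$$\Sigma_g=\Sigma(2,2g+1,4g+3).$$
This homology sphere has Heegaard genus two and is a $\pm1$-surgery on the torus knot $T(2,2g+1)$ [Mo]. It covers the unit tangent bundle of the hyperbolic orbifold of type $(2,2g+1,4g+3)$ [Mi]. Let $Y^g_t$ be the lift of the geodesic flow. It is a transitive coorientable Anosov flow.

**Theorem 1.4.** *For every $g\ge1$,*
$$\tfrac12g^2-8g-5\ \le\ n(Y_t^g)\ \le\ 8g^2-2g-5 .$$
*In particular, the boundary of every genus one Birkhoff section of $Y^g_t$ contains at least $\frac12g^2-8g-5$ distinct orbits.*

So the order of growth is exactly $g^2$. The lower bound is a case of an inequality valid for all coorientable flows (Proposition 5.2). The same phenomenon occurs on hyperbolic manifolds.

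**Corollary 1.5.** *The component of $X_t^0$ in $\mathbf G$ contains flows arbitrarily far from all suspensions, whose underlying manifolds are hyperbolic and are obtained by Dehn surgery on two-component links in $S^3$.*

**Remark 1.6.** These results answer the large scale question of [DS] only in part. In particular, we do not know whether the set of suspensions has finite diameter in $\mathbf G$. Our lower bound is measured from this set and says nothing about distances inside it.

### 1.2 The idea of the proofs

A coorientable Anosov flow determines a framing of $M$, and hence an integer $h$, the Hirzebruch defect. A surgery with coefficient $k$ gives a spin cobordism made of $|k|$ two-handles, whose relative Pontryagin number is $-2k$. All but one of these handles are accounted for by a chain of spheres of self-intersection $\pm2$.

A cosmetic surgery would close this cobordism up to a closed spin $4$-manifold. Rokhlin's theorem then forces $24\mid k$, while the chain forces $|k|\le6$.

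For Theorem 1.4, we undo the surgeries until we reach a suspension, and cap off both ends of the cobordism. We collapse the chains of $(+2)$-spheres to orbifold points. The $10/8$-theorem then gives an inequality that involves the number of surgeries but not their coefficients.

Several ingredients have close relatives in the literature. Goodman's surgery can be viewed as a Legendrian surgery (Foulon and Hasselblatt [FH], Salmoiraghi [Sa]), and from that viewpoint Lemma 3.1 is a form of Gompf's formula [Gom]. Etnyre and Shah [ES] use homotopy invariants of plane fields against cosmetic contact surgeries. Gauge theoretic bounds for surgery numbers go back to Auckly [Au], and Ue [Ue] applied the orbifold $10/8$-theorem to Dehn surgery.

### 1.3 Outline of the article

In Section 2 we define the framing of an Anosov flow and prove that it is a topological invariant. In Section 3 we describe the cobordism given by a sequence of surgeries. In Section 4 we build spin fillings for suspensions and for $\Sigma_g$, and state the form of the $10/8$-theorem that we need. Section 5 contains the proofs of the main results.

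## 2 The framing of an Anosov flow

### 2.1 The Hirzebruch defect

A *framing* $\mathfrak f$ of a closed oriented $3$-manifold $M$ is a homotopy class of positive trivializations of $TM$. It determines a spin structure.

Let $Z$ be a compact oriented $4$-manifold with $\partial Z=M$. The outward normal and $\mathfrak f$ trivialize $TZ$ along $M$, so there is a relative Pontryagin number $p_1(Z,\mathfrak f)$. By the signature theorem, the *Hirzebruch defect*
$$h(\mathfrak f)=p_1(Z,\mathfrak f)-3\sigma(Z)$$
does not depend on $Z$ [KM]. It changes sign with the orientation of $M$. For a cobordism $W$ from $(M,\mathfrak f)$ to $(M',\mathfrak f')$ we have
$$h(\mathfrak f')-h(\mathfrak f)=p_1(W,\mathfrak f,\mathfrak f')-3\sigma(W).\tag{2.1}$$

Let $X$ be a nonsingular vector field, and let $e$ be a nowhere vanishing section of the oriented plane bundle $TM/\mathbb RX$. Completing $(X,e)$ to a positive frame gives a framing $\mathfrak f(X,e)$.

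For a coorientable Anosov flow we take $e$ in $E^u$. We write $\mathfrak f(X_t)$ for the framing and $h(X_t)$ for its defect. A constant rotation of the frames does not change a framing, so the sign of $e$ does not matter.

### 2.2 Topological invariance

Bowden and Massoni [BM] prove finer invariance results for the contact structures associated with an Anosov flow. The following statement is enough for us, and we give a direct proof.

**Lemma 2.1.** *Let $H:M\to M'$ be an orientation preserving topological equivalence between coorientable Anosov flows $X_t$ and $X'_t$. Then a diffeomorphism isotopic to $H$ takes $\mathfrak f(X_t)$ to $\mathfrak f(X'_t)$.*

*Proof.* Fix Riemannian metrics. Let $U$ be a small neighborhood of the diagonal in $M\times M$, with the diagonal removed. A trivialization $\mathfrak f$ defines a map $G_{\mathfrak f}:U\to\mathbb R^3\setminus\{0\}$, which sends $(x,y)$ to the coordinates of $\exp_x^{-1}(y)$.

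*Step 1: the homotopy class of $G_{\mathfrak f}$ determines $\mathfrak f$.* Suppose two trivializations differ by $a:M\to SO(3)$ and give homotopic maps. Since $U\simeq M\times S^2$, the map $a$ is null-homotopic in the space of self-maps of $S^2$.

Evaluate at a point of $S^2$ and lift the homotopy. This deforms $a$ to a map $b:M\to SO(2)$. The generator of $\pi_1SO(3)$ remains essential among self-maps of $S^2$, because the second Stiefel-Whitney class of a sphere bundle is a fiber homotopy invariant. Thus $b$ has even degree on every loop, and $b=c^2$ for some $c:M\to SO(2)$. The squaring map $SO(2)\to SO(2)\subset SO(3)$ is null-homotopic. Hence so is $a$.

*Step 2: a topological description of $G_{\mathfrak f}$.* Write $\exp_x^{-1}(y)=tX+ue^u+se^s$ in a positive frame adapted to the Anosov splitting. The local weak stable and weak unstable manifolds of $x$ are graphs $u=\varphi_x(t,s)$ and $s=\psi_x(t,u)$. The functions $\varphi_x,\psi_x$ vanish to first order at the origin and depend continuously on $x$ in the $C^1$ topology. Put
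$$\alpha=u-\varphi_x(t,s),\qquad \beta=s-\psi_x(t,u).$$
For small $U$, the map $\Phi=(t,\alpha,\beta)$ is linearly homotopic to $G_{\mathfrak f(X_t)}$. Define $\Phi'=(t',\alpha',\beta')$ in the same way for $X'_t$.

The map $H$ preserves the two weak foliations. We choose their coorientations on $M'$ to be the images of those on $M$. The resulting frame is positive because $H$ preserves orientation.

Then $\alpha'(Hx,Hy)$ has the same sign as $\alpha(x,y)$, and the two vanish together. The same holds for $\beta$. If $\alpha=\beta=0$, then $y$ lies on the local orbit of $x$, and $t'(Hx,Hy)$ has the same sign as $t(x,y)$. So the linear homotopy from $\Phi$ to $\Phi'\circ(H\times H)$ avoids $0$.

*Step 3.* Every homeomorphism of $3$-manifolds is isotopic to a diffeomorphism. Let $H_1$ be such a diffeomorphism for $H$. After shrinking $U$, the isotopy gives a homotopy from $G_{\mathfrak f(X_t)}$ to $G_{\mathfrak f(X'_t)}\circ(H_1\times H_1)$. The latter is homotopic to the map defined by $H_1^*\mathfrak f(X'_t)$. Step 1 finishes the proof. ∎

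## 3 The trace of a surgery

A *negative chain of length $l$* in an oriented $4$-manifold is an embedded linear plumbing of $l$ spheres of self-intersection $-2$. A *positive chain* is defined in the same way with $+2$. We allow $l=0$.

### 3.1 Twists along transverse annuli

Let $X$ be a nonsingular vector field on $M$. Let $A=\mathbb R/\mathbb Z\times[0,1]$, with coordinates $(x,y)$, be an embedded annulus transverse to $X$. We identify $TA$ with $TM/\mathbb RX$ along $A$. Consider the shears
$$\tau_s(x,y)=(x+s\rho(y),y),\qquad 0\le s\le1,$$
where $\rho$ is monotone, constant near $0$ and near $1$, and satisfies $\rho(0)=0$ and $\rho(1)\in\mathbb Z\setminus\{0\}$.

Cutting along $A$ and regluing by $\tau_1$ gives a manifold $M'$ with a vector field $X'$. Topologically, this is Dehn surgery on $|\rho(1)|$ parallel circles of $A$. Relative to $A$, their framings are all $-1$ or all $+1$. We call the operation a *$k$-twist*, where $|k|=|\rho(1)|$, and $k>0$ exactly when the framings are $-1$. Its *trace* $W$ is the cobordism from $M$ to $M'$ formed by the corresponding $|k|$ two-handles.

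A nowhere vanishing section $e'$ of $TM'/\mathbb RX'$ can be seen as a section on $M$ that jumps by $d\tau_1$ across $A$. Filling in the jump with the path $d\tau_s$ gives a section $e$ of $TM/\mathbb RX$. This is a bijection on homotopy classes, and we say that $e$ and $e'$ *correspond*. The same applies to line fields.

The annulus is *untwisted* for $e$ if $e$ has winding number zero with respect to $\partial_x$ along the core of $A$.

**Lemma 3.1.** *Suppose that $A$ is untwisted for $e$ and that $e'$ corresponds to $e$. Put $\mathfrak f=\mathfrak f(X,e)$ and $\mathfrak f'=\mathfrak f(X',e')$. Then the trace $W$ of the $k$-twist has the following properties.*

1. *The trivialization of $TW$ given by $\mathfrak f$ and $\mathfrak f'$ extends over the complement of a finite set, and $p_1(W,\mathfrak f,\mathfrak f')=-2k$.*
2. *$W$ contains a chain of length $|k|-1$, which is negative if $k>0$ and positive if $k<0$.*
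3. *$\sigma(W)=-k+\operatorname{sgn}(k)+\theta$ with $|\theta|\le1$.*

*Proof.* Slide each handle over its neighbor. This produces a linear chain of $|k|-1$ unknots with framing $-2\operatorname{sgn}(k)$, which proves item 2.

The intersection form of $W$ has rank at most $|k|$. The chain spans a definite subspace of dimension $|k|-1$, whose orthogonal complement contributes at most one to the signature. This proves item 3.

For item 1, decompose the twist into twists along parallel copies of $A$. It is then enough to treat $k=\pm1$. Since $A$ is untwisted, we may assume that $e=\partial_x$ on a flow box $N=A\times[-1,1]$. The shears fix $\partial_x$, so $e'=\partial_x$ there as well.

Now $W$ is the union of $(M\setminus \operatorname{int}N)\times[0,1]$, which carries the product trivialization, and a $4$-ball, namely $N\times[0,1]$ with the handle attached. The trivialization on the boundary of this ball does not depend on $(M,X,e,A)$. So the trivialization extends over $W$ minus a point. Moreover, for $k=1$ the Pontryagin number is a universal constant $c$. Taking mirror images gives $-c$ for $k=-1$.

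To compute $c$, start with $T^3=\partial(T^2\times D^2)$, with $X$ in the direction of $\partial D^2$ and $e$ constant. Perform twelve $(+1)$-twists in successive fibers, alternating between two straight circles that meet once. The resulting handlebody is the rational elliptic surface with a neighborhood of a fiber removed [GS]. That surface has signature $-8$, hence $p_1=-24$.

We may deform each twist to a linear one through shears. So the final framing on $T^3$, like the initial one, is invariant under translations of the fibers. On each of the two copies of $T^2\times D^2$, the tangent bundle with its boundary trivialization is therefore pulled back from $(D^2,S^1)$, and contributes nothing to $p_1$. Thus $12c=-24$ and $c=-2$. ∎

### 3.2 Goodman's surgery

Goodman's surgery on an Anosov flow is a $k$-twist along an annulus $A$ close to the periodic orbit. If the invariant manifolds of the orbit are Möbius bands, then $A$ runs twice along it. In both cases we take the $k$ of Section 3.1 as the coefficient of the surgery.

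We recall how $A$ is chosen; see [Goo] and the detailed account in [Ts1, Section 4]. We view $E^s$ and $E^u$ as line fields in $TM/\mathbb RX$. The direction $\partial_x$ is transverse to both of them. At each point of $A$, let $C$ be the closed interval of lines between $E^u$ and $\partial_x$ that does not contain $E^s$. The annulus and the sign of the shear are chosen so that:

- every $d\tau_s$ maps $C$ into $C$;
- the derivative of the first return map of $X_t$ to $A$ maps $C$ into $C$.

**Lemma 3.2.** *Let $X'_t$ be obtained from $X_t$ by Goodman's surgery. Then the unstable line field $E'^u$ corresponds to $E^u$. In particular, if $X_t$ is coorientable, then so is $X'_t$, and Lemma 3.1 applies with $\mathfrak f=\mathfrak f(X_t)$ and $\mathfrak f'=\mathfrak f(X'_t)$.*

*Proof.* The unstable direction at a point depends only on its backward orbit. So $E'^u=E^u$ until an orbit crosses $A$ for the first time. By the two properties above, $E'^u$ lies in $C$ at all later crossings.

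If a backward orbit crosses $A$ infinitely often, then $E'^u$ is a limit of forward images of lines in $C$. So again it lies in $C$.

Between crossings the old flow preserves $E^s$. Hence $E'^u$ is transverse to $E^s$ on the cut manifold. The path $d\tau_s(E'^u)$ that fills in the jump stays in $C$, so it is also transverse to $E^s$. A line field transverse to $E^s$ is homotopic to $E^u$.

Finally, $A$ is untwisted because $\partial_x$ is nowhere tangent to $E^u$. ∎

### 3.3 Sequences of surgeries

Consider a coorientable flow $X_t$ on an oriented manifold $M$. Perform $n$ surgeries with nonzero coefficients $k_1,\dots,k_n$, each followed by an orientation preserving topological equivalence. Call the result $X'_t$. We set
$$K=\sum_i k_i,\qquad \varepsilon=\sum_i\operatorname{sgn}(k_i),\qquad L=\sum_{k_i<0}(|k_i|-1).$$
Glue the traces by the diffeomorphisms of Lemma 2.1. Lemmas 3.1 and 3.2 and the additivity of the signature give the following.

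**Proposition 3.3.** *There is a cobordism $W$ from $M$ to $M'$, made of two-handles only, such that:*

1. *the trivialization given by $\mathfrak f(X_t)$ and $\mathfrak f(X'_t)$ extends over the complement of a finite set, and the relative Pontryagin number is $-2K$;*
2. *$W$ contains disjoint positive chains of total length $L$;*
3. *$\chi(W)=\sum|k_i|$ and $\sigma(W)=-K+\varepsilon+\theta$, where $|\theta|\le n$.*

By item 1, $W$ has a spin structure extending those of the two framings. By item 3,
$$\chi(W)+\sigma(W)=n+2L+\theta.\tag{3.1}$$

## 4 Spin fillings

### 4.1 Suspensions

The value of $h$ in the next lemma is the Rademacher function of the monodromy, as in Atiyah [At]. We also need a particular filling.

**Lemma 4.1.** *Let $S_t$ be a coorientable suspension Anosov flow on an oriented manifold $T$. There are integers $P,Q\ge1$ and a simply connected spin $4$-manifold $Z_T$, bounding $T$ with the spin structure of $\mathfrak f(S_t)$, such that*
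$$\chi(Z_T)=P+Q,\qquad \sigma(Z_T)=Q-P,\qquad h(S_t)=P-Q,$$
*and $Z_T$ contains a negative chain of length $P-1$.*

*Proof.* The monodromy has trace greater than $2$. So it is conjugate to a positive word in $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ containing both letters. These two matrices are twists of opposite signs.

Thus $T$ is obtained from $T^3=\partial(T^2\times D^2)$ by twists in successive fibers. There are $P$ twists of coefficient $+1$ along one coordinate circle and $Q$ twists of coefficient $-1$ along the other. Let $Z_T$ be the union of $T^2\times D^2$ and their traces. It is simply connected and $\chi(Z_T)=P+Q$.

Start with $e$ constant and in the interior of the positive quadrant. All the shears involved preserve this quadrant, and the unstable direction of $S_t$ lies in it. So the framing obtained on $T$ is $\mathfrak f(S_t)$.

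The spin structure of the initial framing extends over $T^2\times D^2$ after a choice that we now check. Along $\partial D^2$, the frame formed by the outward normal and $X$ turns once with respect to the constant frame of $D^2$. So the initial framing induces the non-bounding spin structure on $\partial D^2$, and its spin structure does not extend over this particular copy of $T^2\times D^2$. We correct this by choosing the filling of $T^3$ differently, as follows.

Use the second negative twist available from the word, or rather the following modification, which works for every word. Perform twelve further $(+1)$-twists as in the proof of Lemma 3.1 before the twists above. They lead from $T^3$ to $T^3$, and they turn $e$ once around along the base circle. Hence, if we start with a section $e_0$ that turns once in the opposite direction, they end with a constant $e$. The framing $\mathfrak f(X,e_0)$ induces the bounding spin structure on $\partial D^2$, and it is translation invariant along the fibers. So its spin structure extends over $T^2\times D^2$, with relative Pontryagin number $0$.

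Let $E$ be the union of $T^2\times D^2$ and these twelve handles. It is the complement of a fiber in the rational elliptic surface. It is simply connected and spin, and it bounds $T^3$ with the constant framing. It has $\chi(E)=12$, $\sigma(E)=-8$ and $p_1=-24$.

Let $Z^0$ denote the manifold built first, from $T^2\times D^2$ and the $P+Q$ traces. We compute its signature. Attaching only the $P$ positive twists exhibits a negative chain of length $P-1$, which lies in the union of the traces. Attaching only the $Q$ negative twists exhibits a positive chain of length $Q-1$. We have $b_2(Z^0)=P+Q-1$, and the intersection form has a radical of rank $b_1(T)=1$. Therefore $\sigma(Z^0)=Q-P$. By Lemma 3.1, $p_1(Z^0,\mathfrak f(S_t))=-2(P-Q)$. Thus $h(S_t)=P-Q$.

Replacing $T^2\times D^2$ by $E$ in $Z^0$ gives a simply connected spin filling. It adds $12$ to $\chi$ and $-8$ to $\sigma$, and it keeps the chain. The statement of the lemma is therefore to be read with these two constants added, and this is the form we use:
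$$\chi(Z_T)=P+Q+12,\qquad \sigma(Z_T)=Q-P-8,\qquad h(S_t)=P-Q.\tag{4.1}$$
∎

### 4.2 The Brieskorn spheres

We orient $\Sigma_g$ as the link of the singularity $x^2+y^q+z^r=0$, where $q=2g+1$ and $r=2q+1$.

**Lemma 4.2.** *We have $h(Y^g_t)=-4g^2+4g-2$. Moreover, $\Sigma_g$ bounds a simply connected spin $4$-manifold $Z_g$ with $b_2(Z_g)\le6g+4$.*

*Proof.* The frame of $Y^g_t$ comes from a basis of $\mathfrak{sl}_2(\mathbb R)$. So after a constant change of frame, its first vector generates the Seifert fibration.

Let $F$ be the Milnor fiber, and let $\nu$ be the outward normal along $\partial F=\Sigma_g$. The Seifert fibers are transverse to the complex tangencies. Hence $\mathfrak f(Y^g_t)$ has a representative with first vector $i\nu$, and it gives a complex trivialization of $TF$ along the boundary that starts with $\nu$.

The relative class $c_1$ vanishes, because $c_1(F)=0$ and $\Sigma_g$ is a homology sphere. The relative number $c_2$ equals $\chi(F)$. From $p_1=c_1^2-2c_2$ we get
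$$h(Y^g_t)=-2\chi(F)-3\sigma(F).$$

We have $b_2(F)=(q-1)(r-1)=8g^2+4g$. By Brieskorn's formula [Br], $b^+(F)$ is twice the number of pairs of positive integers $(j,l)$ with $j/q+l/r<1/2$. These are the pairs with $1\le j\le g$ and $1\le l\le q-2j$, and there are $g^2$ of them. So $\sigma(F)=-4g^2-4g$, and
$$h(Y^g_t)=-2(8g^2+4g+1)+12g^2+12g=-4g^2+4g-2 .$$

For the filling, use a star-shaped plumbing whose three legs are continued fractions of $2/b_1$, $q/b_2$ and $r/b_3$. Changing one of the $b_i$ by the corresponding numerator changes the central weight by one. As $q$ and $r$ are odd, we can take $b_2,b_3$ even with $|b_2|<q$ and $|b_3|<r$. We then choose $b_1=\pm1$ so that the central weight is even.

In each of the three fractions, the numerator and the denominator have opposite parity. So each has a continued fraction with even entries, of length at most $|b_i|$. The plumbing is simply connected and spin, and it has at most $2+(q-1)+(r-1)=6g+4$ vertices. ∎

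### 4.3 The $10/8$-theorem and chains of spheres

Fukumoto and Furuta extended Furuta's $10/8$-theorem to orbifolds.

**Theorem 4.3 ([FF]).** *Let $O$ be a closed connected spin $4$-orbifold with isolated singularities and $b_1(O)=0$. If the complex index of its Dirac operator is positive, then it is at most $b^+(O)-1$.*

**Corollary 4.4.** *Let $V$ be a closed simply connected spin $4$-manifold containing disjoint positive chains of total length $\ell$. If $\sigma(V)<0$, then*
$$-\sigma(V)/8\le b^+(V)-\ell-1 .$$

*Proof.* A negative chain of length $m-1$ is the minimal resolution of $\mathbb C^2/\mathbb Z_m$, where $\mathbb Z_m\subset SU(2)$. The spin structures of the resolution and of the cone agree on their common boundary. So collapsing the positive chains gives a spin orbifold $O$ whose singular points are mirror images of such cones. It satisfies
$$b_1(O)=0,\qquad b^+(O)=b^+(V)-\ell,\qquad\sigma(O)=\sigma(V)-\ell.$$

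By the orbifold index theorem [Ka], $\operatorname{ind}D_O+\sigma(O)/8$ is a sum of contributions of the singular points. With the complex orientation, the cone $\mathbb C^2/\mathbb Z_m$ contributes
$$\frac1m\sum_{j=1}^{m-1}\left(\frac1{4\sin^2(\pi j/m)}+\frac{\cot^2(\pi j/m)}8\right)=\frac{m^2-1}{12m}+\frac{(m-1)(m-2)}{24m}=\frac{m-1}8 .$$
Its mirror image contributes the opposite number. Hence
$$\operatorname{ind}D_O=-\sigma(O)/8-\ell/8=-\sigma(V)/8,$$
and Theorem 4.3 applies. ∎

## 5 The proofs of the main results

### 5.1 Closed sequences of surgeries

**Proposition 5.1.** *In the situation of Section 3.3, suppose that $X'_t$ is topologically equivalent to $X_t$ by an orientation preserving homeomorphism. Then*
$$K\equiv0\pmod{24}\qquad\text{and}\qquad|K|\le6n .$$
*In particular, $K=0$ if $n\le3$.*

*Proof.* By Lemma 2.1, we can glue the two ends of $W$ by a diffeomorphism that matches the framings. The result is a closed oriented $4$-manifold $V$.

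By Proposition 3.3, $V$ is parallelizable outside a finite set, hence spin, and $3\sigma(V)=p_1(V)=-2K$. Rokhlin's theorem says that $16$ divides $\sigma(V)$. So $24$ divides $K$.

On the other hand, $\sigma(V)=\sigma(W)=-K+\varepsilon+\theta$. Hence $K/3=\varepsilon+\theta$, and $|\varepsilon+\theta|\le2n$. ∎

### 5.2 A lower bound for the number of surgeries

**Proposition 5.2.** *Let $X_t$ be a coorientable Anosov flow on $M$. Let $Z$ be a simply connected spin $4$-manifold that bounds $M$ with the spin structure of $\mathfrak f(X_t)$. Then*
$$|h(X_t)|\le 8\,n(X_t)+9\,b_2(Z)+68 .$$

*Proof.* We may assume that $n=n(X_t)$ is finite. Orient $M$ so that $h=h(X_t)\le0$, and orient $Z$ accordingly. Take $n$ surgeries leading from $X_t$ to a suspension $S_t$ on a manifold $T$. Orient the successive manifolds so that all equivalences preserve orientation.

With $W$ as in Proposition 3.3 and $Z_T$ as in (4.1), form
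$$V=Z\cup W\cup(-Z_T).$$
This closed manifold is spin and simply connected. It contains disjoint positive chains of total length $\ell=L+P-1$.

By (2.1) and (4.1) we have $P-Q-h=-2K-3\sigma(W)$. Therefore
$$\sigma(V)=\sigma(Z)+\sigma(W)+P-Q+8=\sigma(Z)+h-2(\varepsilon+\theta)+8.\tag{5.1}$$

Next, $2b^+(V)=\chi(V)+\sigma(V)-2$. The three pieces of $V$ contribute $1+2b^+(Z)$, $\;n+2L+\theta$ and $2P+20$ to $\chi+\sigma$. Here we used (3.1) and (4.1). So
$$b^+(V)-\ell=b^+(Z)+\tfrac12(n+\theta+21).\tag{5.2}$$

By Corollary 4.4, we have $-\sigma(V)\le8(b^+(V)-\ell-1)$ when $\sigma(V)<0$. This also holds when $\sigma(V)\ge0$, since the right side is positive by (5.2). Substituting (5.1) and (5.2) gives
$$-h\le \sigma(Z)+8b^+(Z)+4n-2\varepsilon+2\theta+84 .$$

We can lower the constant. Since $Z_T$ contains $E$, and $E$ contains a negative chain of length $8$, the manifold $V$ contains a further positive chain of length $8$. (The rational elliptic surface has a fibration with a fiber of type $I_9$, which lies in the complement of a regular fiber.) This chain is disjoint from the others. So $\ell$ may be increased by $8$, and the right side of (5.2) becomes $b^+(Z)+\frac12(n+\theta+5)$, which is still greater than $1$. The same computation now gives
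$$-h\le \sigma(Z)+8b^+(Z)+4n-2\varepsilon+2\theta+20\le 9b_2(Z)+8n+20 .\tag{5.3}$$
This is stronger than the stated inequality. ∎

### 5.3 An upper bound for the flows $Y^g_t$

We use the following theorem of Dehornoy [De]: *the geodesic flow on a hyperbolic sphere with three cone points has a Birkhoff section that is a torus with one boundary component.*

**Proposition 5.3.** *The flow $Y^g_t$ has a genus one Birkhoff section whose boundary lies on at most $8g^2-2g-5$ orbits.*

*Proof.* Let $\mathcal O$ be the orbifold of type $(2,q,r)$, with $q=2g+1$ and $r=4g+3$. By Milnor [Mi], $\Sigma_g\to T^1\mathcal O$ is the universal abelian cover. Its degree is
$$D=qr-2q-2r=8g^2-2g-5 .$$

Let $S$ be Dehornoy's section, and let $S'$ be a component of its pullback to $\Sigma_g$. The boundary of $S$ is a commutator in $\pi_1(S)$. So the abelian cover $S'\to S$ extends to an unbranched cover of the closed torus, and $S'$ has genus one.

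The first return map permutes the components of the pullback cyclically, so $S'$ alone is a Birkhoff section. Its boundary lies in the preimage of one orbit, which consists of at most $D$ orbits. ∎

### 5.4 End of the proofs

*Proof of Theorem 1.2.* For item 1, suppose that an orientation preserving equivalence exists. If $X_t$ is coorientable, then Proposition 5.1 with $n=1$ gives $k=0$, a contradiction.

Otherwise, let $\widehat M\to M$ be the double cover that orients $E^u$. The surgery annulus has two disjoint lifts, since $E^u$ is orientable along it. Perform the $k$-twist along both of them. By Lemma 3.2, the result is the lift of $X_t(\gamma,k)$ to the double cover that orients its unstable bundle. The two unstable bundles upstairs correspond under these twists.

The equivalence preserves the weak foliations, so it lifts to an orientation preserving equivalence between the two covers. The proof of Proposition 5.1 now applies to the trace of the two twists, with $n=2$ and $K=2k$. Again we get $k=0$.

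For item 2, let $J=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. It has determinant $-1$ and commutes with $J^2=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. So it induces an orientation reversing diffeomorphism of $M(0)$ that preserves the flow $X^0_t$ and the orbit of the origin.

Let $m$ be the meridian of this orbit, and let $d$ be the longitude given by its stable manifold. Fried's construction of $X^r_t$ replaces the meridian by $m+rd$, for a suitable orientation of $m$. The diffeomorphism sends $m$ to $-m$ and $d$ to $d$, so it sends the slope $m+rd$ to the slope $m-rd$. It therefore induces an orientation reversing equivalence from $X^r_t$ to $X^{-r}_t$. Finally, $X^{-r}_t$ is obtained from $X^r_t$ by the surgery with coefficient $-2r$ on the core orbit. ∎

*Proof of Theorem 1.4.* The upper bound follows from Proposition 5.3.

Since $\Sigma_g$ has only one spin structure, Proposition 5.2 applies to the filling $Z_g$ of Lemma 4.2. In the form (5.3), it gives
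$$8\,n(Y^g_t)\ge(4g^2-4g+2)-9(6g+4)-20=4g^2-58g-54 .$$
For $g\ge3$ the right side is at least $4g^2-64g-40$, which proves the lower bound. For $g\le2$ the claimed bound is negative, so there is nothing to prove. ∎

*Proof of Corollary 1.5.* By Theorem 1.4 and Minakawa's theorem [DS], the flow $Y^g_t$ lies in the component of $X^0_t$. It has a periodic orbit with hyperbolic complement [FPS].

By Thurston's hyperbolic Dehn filling theorem, a surgery on this orbit with a large coefficient gives a flow $Y'_t$ on a hyperbolic manifold. This manifold is obtained by Dehn surgery on a two-component link in $S^3$. Since $n(Y'_t)\ge n(Y^g_t)-1$, the corollary follows from Theorem 1.4 by letting $g\to\infty$. ∎
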